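\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{propo}{Proposition}[section]
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theor}[propo]{Theorem}
\newtheorem{lemma}[propo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[propo]{Definition}
\theoremstyle{remark}
\newtheorem{remar}[propo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\dia}{\Diamond}
\newcommand{\sn}[1]{\langle #1\rangle}

\title{Simplicial arrangements of rank at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every irreducible simplicial arrangement of real hyperplanes of rank at least five is crystallographic. In these ranks the classification of finite Weyl groupoids by Cuntz and Heckenberger is therefore a classification of all simplicial arrangements. The irreducible ones are the arrangements of type $A$, the arrangements between types $D$ and $B$, and $13$ sporadic examples. The bound five is sharp.
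\end{abstract}

\maketitle

\section{Introduction}

A finite arrangement of hyperplanes in a real vector space is called simplicial if all its chambers are open simplicial cones. The notion goes back to Melchior \cite{Me}, and it became prominent when Deligne \cite{De} showed that the complexified complements are aspherical. Classifying simplicial arrangements is an old problem. In rank three there is Gr\"unbaum's catalogue \cite{Gr}. It was completed up to $27$ lines by Cuntz \cite{Cu12}, and new examples are still being found \cite{Si}. In rank four there is a catalogue by Gr\"unbaum and Shephard \cite{GS}, updated by Geis \cite{Ge}. The introduction of \cite{Ge} records the belief that each rank greater than three contains only finitely many irreducible simplicial arrangements.

The known results in higher rank need an additional hypothesis. A simplicial arrangement is \emph{crystallographic} if its normal vectors can be scaled such that, for every chamber, all of them are integer combinations of the normals of the walls. Such scaled arrangements correspond to finite Weyl groupoids \cite{Cu11}, which were classified by Cuntz and Heckenberger \cite{CH}. Later Cuntz and M\"ucksch \cite{CM} proved that irreducible \emph{supersolvable} simplicial arrangements of rank at least four are crystallographic. Geis \cite{Ge} obtained finiteness in rank four for simply laced arrangements whose characteristic polynomial has only real roots.

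We show that from rank five on no hypothesis is needed. For $0\le k\le r$ let $\Ac_r^k$ be the arrangement with normals $\ep_i\pm\ep_j$ ($1\le i<j\le r$) and $\ep_1,\dots,\ep_k$. Thus $\Ac_r^0$ is of type $D_r$ and $\Ac_r^r$ is of type $B_r$.

\begin{theor}\label{main}
Every irreducible simplicial arrangement of rank $r\ge5$ is crystallographic. It is therefore linearly isomorphic to one of the following:
\begin{enumerate}
\item the reflection arrangement of type $A_r$;
\item one of the arrangements $\Ac_r^k$, $0\le k\le r$;
\item one of the $13$ sporadic arrangements of ranks $5$ to $8$ in \cite[App.~B]{CH}, which include those of types $E_6$, $E_7$ and $E_8$.
\end{enumerate}
\end{theor}

\begin{remar}
The range of ranks is optimal, since the arrangements of types $H_3$ and $H_4$ are not crystallographic. The classification in ranks three and four remains open.

The new assertion is the first sentence of the theorem. Its proof needs no computer and uses from \cite{CH} only the existence of four explicit root sets. The list then follows from \cite[Thm.~1.1]{CH}, whose proof is computer assisted.
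\end{remar}

\begin{remar}
By \cite[Thm.~3.7]{CL}, Theorem \ref{main} says that the irreducible simplicial arrangements of rank at least five are exactly the restrictions of irreducible Weyl arrangements of these ranks. They are inductively free by \cite{BC}. The theorem applies to strongly inscribable arrangements \cite{MS} and to the arrangements of Euclidean $\vee$-systems \cite{BPV}, since both are simplicial. In particular it proves the conjecture of \cite{MS}, that strongly inscribable arrangements are restrictions of reflection arrangements, for irreducible arrangements of rank at least five.
\end{remar}

The proof has a geometric and an arithmetic part. In rank five, the restriction to an intersection of codimension two is an arrangement of lines in the projective plane. We mark the lines whose localization is irreducible and apply the Sylvester--Gallai theorem to the marked lines. This shows that localizations of rank two have at most four hyperplanes. A refinement in the spirit of Kelly and Moser \cite{KM}, who look for ordinary points next to a given line, then determines the localizations of rank three. These force the arrangement to be defined over $\ZZ[\frac12]$, and reduction modulo $3$ gives enough control to remove the denominators. Reduction of roots modulo an integer was used for crystallographic arrangements in \cite{Cu19}.

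Section \ref{s2} fixes notation and attaches a polygon to each flag of flats of ranks two and three. Section \ref{s3} treats lines with at most four vertices. The localizations of ranks two and three are determined in Section \ref{s4}, and integrality is proved in Section \ref{s5}. The appendix gives the resulting numbers of arrangements.

\section{Simplicial arrangements and profiles}\label{s2}

\subsection{Chambers and Coxeter graphs}

We follow \cite[Sects.~2, 3]{CM}. Throughout, $\Ac$ is a simplicial arrangement in a real vector space $V$ of dimension $r$. A \emph{root} is any nonzero $\al\in V^*$ with $\ker\al\in\Ac$. When roots are counted or listed, proportional ones are identified. A \emph{flat} is a subspace $X\subseteq V^*$ spanned by roots. Its rank is $\dim X$, and $|X|$ is the number of its roots. The roots in $X$ define the localization $\Ac_X$, and the images of the other roots in $V^*/X$ define the restriction $\Ac^X$. Both are simplicial. We call $X$ irreducible if $\Ac_X$ is irreducible.

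A \emph{basis} of a chamber $K$ consists of inward normals $\al_1,\dots,\al_r$ of its walls. Every flat is spanned by part of a basis of some chamber. The chamber $K_i$ on the other side of $\ker\al_i$ has the \emph{induced basis}
\[ -\al_i,\qquad \al_j+a_{ij}\al_i\quad(j\ne i), \]
with real numbers $a_{ij}\ge0$. Put $m_{ij}=|\sn{\al_i,\al_j}|$. Then $a_{ij}=0$ if $m_{ij}=2$, and $a_{ij}a_{ji}\ge1$ otherwise, with equality if and only if $m_{ij}=3$. The \emph{Coxeter graph} of $K$ joins $i$ and $j$ if $m_{ij}\ge3$. It is connected if and only if $\Ac$ is irreducible \cite[Lemma 3.5]{CM}.

Arrangements of rank three are viewed in the projective plane. If $t_k$ denotes the number of vertices on exactly $k$ lines, then Euler's formula gives Melchior's equation
\begin{equation}\label{melchior}
t_2=3+\sum_{k\ge4}(k-3)t_k .
\end{equation}

\begin{lemma}\label{basic}
Let $\Ac$ be irreducible.
\begin{enumerate}
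\item An irreducible flat lies in irreducible flats of all larger ranks up to $r$.
\item If $r=3$, then no edge joins two double points, and every line has at least three vertices.
\item All restrictions of $\Ac$ are irreducible.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) and the first claim of (2) hold because Coxeter graphs are connected. Suppose that a line has only two vertices, and send it to infinity. The other lines form two parallel classes. Either one class is a single line, and $\Ac$ is reducible, or some cell is a parallelogram. This proves (2).

For (3) it suffices to restrict to a wall $\ker\al_i$ of $K$. In the graph of the corresponding facet, $j$ and $k$ are joined if they were joined before. By (2) they are also joined if both were joined to $i$. So this graph is connected.
\end{proof}

The next lemma is a real analogue of the fact that a finite Weyl groupoid has a Cartan matrix of finite type \cite{HV}.

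\begin{lemma}\label{tree}
Some chamber of $\Ac$ has a Coxeter graph without cycles.
\end{lemma}
\begin{proof}
Choose one root $\al$ for each hyperplane and put $h=\sum|\al|$. Let $K$ minimize the volume of the simplex $\{x\in K\mid h(x)\le1\}$. Scale its basis such that the dual basis satisfies $h(v_j)=1$ for all $j$. The new extreme ray of $K_i$ is spanned by $v_i'=-v_i+\sum_{j\ne i}a_{ij}v_j$. Minimality gives $h(v_i')\le1$. Hence
\[ \sum_{j\ne i}a_{ij}=h(v_i+v_i')<h(v_i)+h(v_i')\le2 . \]
Since $a_{ij}+a_{ji}\ge2$ on every edge, summing over the vertices of a cycle gives a contradiction.
\end{proof}

\begin{defin}
A flat of rank two is a \emph{$B_2$-flat} if it has a basis $e_1,e_2$ such that its roots are $e_1$, $e_2$, $d_1=e_1+e_2$ and $d_2=e_1-e_2$. The two \emph{pairs} $\{e_1,e_2\}$ and $\{d_1,d_2\}$ play symmetric roles. We say that $\Ac$ satisfies (H) if every flat of rank two with more than three roots is a $B_2$-flat.
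\end{defin}

Under (H) we have $a_{ij}a_{ji}=m_{ij}-2$. In a $B_2$-flat we write $(a,b)$ for $ae_1+be_2$ and put $\dia=\{\pm e_1,\pm e_2\}$. A \emph{rectangle} is a parallelogram whose sides are parallel to one pair. It is a \emph{square} if its diagonals are parallel to the other pair.

\subsection{Profiles}

Let $X\subset Y$ be flats of ranks two and three, and fix $\ell\in Y\setminus X$. The roots in $Y\setminus X$ are the elements of $\ell+S$ for a finite set $S\subset X$. We call $S$ the \emph{profile} of $Y$ along $X$, and its convex hull $Q$ the \emph{polygon} of $Y$. Both are well defined up to translation and a nonzero scalar. Under (H), a line parallel to a root of $X$ contains at most three points of $S$, and three such points are equally spaced.

\begin{lemma}\label{polygon}
Let $Y$ be irreducible and $m=|X|$.
\begin{enumerate}
\item The normal fan of $Q$ is coarser than the fan of $\Ac_X$. Of two consecutive rays of $\Ac_X$ at least one is normal to an edge of $Q$, and both are if $m=2$. In particular $Q$ has at least $m$ edges. If $X$ is a $B_2$-flat and $Q$ has four edges, then $Q$ is a rectangle.
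\item Let $\xi,\eta$ be a basis of a chamber of $\Ac_X$. Then $S\subset q+\RR_{\ge0}\xi+\RR_{\ge0}\eta$ for some $q\in S$. Let $\lambda,\mu>0$ be minimal with $q+\lambda\xi,\,q+\mu\eta\in S$, with value $\infty$ if there is no such point. Then every point $q+s\xi+t\eta\ne q$ of $S$ satisfies $s/\lambda+t/\mu\ge1$.
\item Let $X$ be a $B_2$-flat and $Q=[0,p]\times[0,p']$. Then the points of $S$ next to $0$ on the two sides are $(\lambda,0)$ and $(0,\lambda)$ for the same $\lambda$. All $(a,b)\ne0$ in $S$ satisfy $a+b\ge\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the chamber of $\Ac_Y$ on which $\xi$, $\eta$ and all of $\ell+S$ are positive. It has the walls $\xi$, $\eta$ and exactly one further wall $\ell+q$. Thus $S\subset q+\RR_{\ge0}\xi+\RR_{\ge0}\eta$. In the Coxeter graph, $\ell+q$ is joined to $\xi$ if and only if $Q$ has an edge at $q$ parallel to $\xi$. As the graph is connected, (1) follows.

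The adjacent chamber across $\ell+q$ has the basis
\[ -(\ell+q),\qquad \xi+(\ell+q)/\lambda,\qquad \eta+(\ell+q)/\mu. \]
All other elements of $\ell+S$ are positive on it, which is (2). For (3), apply (2) to the bases $e_1,e_2-e_1$ and $e_2,e_1-e_2$.
\end{proof}

\section{Lines with few vertices}\label{s3}

\subsection{Rank three}

In this subsection we consider an irreducible simplicial arrangement of rank three, with one of its lines at infinity. The other lines fall into parallel \emph{classes}, which are cyclically ordered by direction. A class is \emph{thin} if it consists of one line. By Lemma \ref{basic}, two consecutive classes are never both thin.

\begin{lemma}\label{mirror}
Let $\{l\}$ be a thin class with neighbours $U$ and $W$. Each of the two outermost lines of $U$ meets an outermost line of $W$ on $l$. At these two points the three lines are consecutive, with $l$ in the middle.
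\end{lemma}
\begin{proof}
Let $p$ be the first or last finite vertex of $l$. The two triangles along the unbounded edge of $l$ at $p$ have their third vertices at the directions of $U$ and $W$. Their remaining sides therefore lie on the lines of $U$ and $W$ through $p$. These lines are outermost by the choice of $p$.
\end{proof}

Below we use that a parallelogram is cut into triangles by parallel lines only if there is exactly one such line and it is a diagonal.

\begin{lemma}\label{three}
Suppose that there are three classes, given by $u\in U$, $v\in W$ and $u+v\in T$. If $|T|=1$, then $|U|=|W|=2$. If no class is thin, then $U,W,T$ are arithmetic progressions with the same difference and at most three terms.
\end{lemma}
\begin{proof}
Let $|U|,|W|\ge2$. Every bounded cell of the grid formed by $U$ and $W$ is cut along a diagonal. So $U$ and $W$ are progressions with the same difference, and $|T|\ge|U|+|W|-3$. This gives the first claim. If no class is thin, the same holds for every permutation of the classes. Adding two of the inequalities gives the bound three.
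\end{proof}

Now suppose that there are four classes $U,T,W,\{l\}$ in this cyclic order. By Lemma \ref{mirror} there are coordinates in which $l$ is the line $u=v$, and the classes $U,W$ are given by $u\in U$, $v\in W$ with $\{0,1\}\subseteq U,W\subset[0,1]$. The lines of $T$ have negative slope.

\begin{lemma}\label{four}
\begin{enumerate}
\item If $T$ is thin, its line is $u+v=1$, and $U,W\subseteq\{0,\frac12,1\}$.
\item If $T$ has three lines, their slope is $-1$.
\item Suppose that the lines of $T$ are given by $u+v\in T$, with $|T|\ge2$. Then $U=W=\{0,\delta,2\delta,\dots,1\}$ for some $\delta\in\{1,\frac12,\frac13\}$, and $T\subseteq\{1-\delta,1,1+\delta\}$. Moreover $1\in T$ if $\delta<1$, and $|T|=3$ if $\delta=\frac13$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma \ref{mirror} the line of $T$ is the second diagonal of the unit square. The points $(c,1)$ with $c\in U\setminus\{0,1\}$ are consecutive double points, so there is at most one. The two triangles below it share an edge on $u=c$ and have a side on one diagonal each. Hence $c=\frac12$. The same argument applies to $W$.

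(2) Let $u_*,v_*$ be the smallest positive elements of $U,W$, and let $u^*,v^*$ be their largest elements below $1$. All finite vertices of $l$ lie in the unit square, so every line of $T$ meets this square.

Suppose that such a line meets $u=1$ at a height in $(0,1]$. Then it crosses the half-strip $u>1$, $0<v<v_*$, which no line of another class enters. The pieces of the half-strip are triangles only if just one line crosses it and this line passes through $(1,v_*)$. Arguing in the same way along the bottom side, we see that every line of $T$ passes through one of the points
\[ (1,v_*),\quad(1,0),\quad(u^*,0). \]
By symmetry it also passes through one of $(u_*,1)$, $(0,1)$, $(0,v^*)$. If there are three lines, the middle one therefore joins $(1,0)$ and $(0,1)$.

(3) By the above, $T$ has at most one element on each side of $1$. Using the symmetry $(u,v)\mapsto(1-u,1-v)$ we may assume that it has an element $1+\delta>1$. Then $\delta=u_*=v_*$. The case $\delta=1$ is clear, so let $\delta<1$.

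The grid cells in $[\delta,1]\times[0,\delta]$ are not cut by $l$, so each is cut along a diagonal by a line of $T$. Hence $U=\{0,\delta,\dots,1\}$ and $2\delta,3\delta,\dots,1\in T$. Likewise $W=U$. All claims follow.
\end{proof}

\subsection{Rank four}

Let $X$ be a flat of rank two with $m\ge4$ roots. We call a flat $Y\supset X$ of rank three \emph{marked} if it is irreducible. An unmarked flat has exactly one root outside $X$.

Let $Z\supset X$ be an irreducible flat of rank four. The flats of rank three between $X$ and $Z$ are the hyperplanes of $(\Ac_Z)^X$. There are at least three of them, and they are cyclically ordered. No two consecutive ones are unmarked, since otherwise a chamber of $\Ac_Z$ would have a disconnected graph. The \emph{type} of $Z$ is the corresponding cyclic word, with $\bullet$ for marked and $\circ$ for unmarked.

Let $\gamma\in X$ be a root and $\varphi\ne0$ a linear form on $X$ with $\varphi(\gamma)=0$. The \emph{slice} at $\gamma$ is the restriction of $\Ac_Z$ to $\ker\gamma$, with the line defined by $X$ at infinity. It is irreducible of rank three. A flat with roots $\ell+S$ becomes the class $-\ell\in\varphi(S)$. This class is thin if and only if the flat is unmarked.

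By Lemma \ref{polygon}(1), a polygon is determined by the extreme values of these forms $\varphi$. Lemma \ref{mirror} thus gives the following.

\begin{lemma}\label{same}
Suppose that an unmarked flat lies between $Y$ and $Y'$. Write its root as $\ell-\ell'$ with $\ell\in Y$, $\ell'\in Y'$. Then the polygons of $Y$ and $Y'$ with respect to $\ell$ and $\ell'$ are equal.\qed
\end{lemma}

\begin{propo}\label{ordinary}
Suppose that exactly two flats between $X$ and $Z$ are marked. Then $X$ is a $B_2$-flat and $Z$ is of type $(\bullet\circ\bullet\,\circ)$. For suitable $e_1,e_2,\ell,\ell'$, the roots in $Z\setminus X$ are
\[ \ell\pm\ell',\qquad \ell+S,\qquad \ell'+S',\qquad\text{with }\dia\subseteq S,S'\subseteq\dia\cup\{0\}. \]
\end{propo}
\begin{proof}
The type is $(\bullet\bullet\circ)$ or $(\bullet\circ\bullet\,\circ)$. Let $S$ be one of the two profiles. Its polygon $Q$ has at least $m\ge4$ vertices.

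In the first case $|\varphi(S)|=2$ for every $\varphi$, by Lemma \ref{three}. So $Q$ has four vertices and two edges parallel to each root of $X$, which is impossible.

In the second case choose $\ell,\ell'$ in the span of the two unmarked roots, such that $\ell-\ell'$ is one of them. By Lemma \ref{four}(1) the other one is $\ell+\ell'$, and each set $\varphi(S)$ is of the form $\{\pm c\}$ or $\{0,\pm c\}$. Hence $Q=-Q$, and $Q$ has at most six vertices. If it had six, it would have two edges parallel to each of the $m\ge4$ roots. So $Q$ is a parallelogram and $m=4$.

As $|\varphi(S)|\le3$, the two roots not parallel to the sides are parallel to the diagonals. Thus $X$ is a $B_2$-flat and we may take $\dia$ as the vertex set of $Q$. Both coordinates take only the values $0,\pm1$ on $S$, so $S\subseteq\dia\cup\{0\}$. By Lemma \ref{same} the same holds for $S'$.
\end{proof}

We will need the two sets
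\[ S_R=\{\pm\tfrac12\}\times\{0,\pm1\},\qquad
S_P=\{(-\tfrac32,0),\,(\tfrac12,0),\,(-\tfrac12,\pm1),\,(\tfrac32,\pm1)\}. \]
They are the profiles, along the span of the first two simple roots, of the crystallographic arrangements Nr.~1 and Nr.~2 of rank three in \cite[App.~B]{CH}. We call these two arrangements \emph{exceptional}.

\begin{propo}\label{exc}
Assume \textup{(H)}. Suppose that exactly three flats $Y,Y_0,Y'$ between $X$ and $Z$ are marked, and that $Y_0$ is next to both $Y$ and $Y'$. Suppose that $Y_0$ has profile $\dia$ or $\dia\cup\{0\}$, and that the polygon of $Y$ is not a square.

Then $Z$ is of type $(\bullet\bullet\bullet\,\circ)$. For suitable $\ell\in Y$ and $\ell'\in Y'$, the roots in $Z\setminus X$ are
\[ \ell-\ell',\qquad \ell+S,\qquad \ell'+S,\qquad \ell+\ell'+S_0. \]
Up to a symmetry of $\dia$, the pair $(S,S_0)$ is $(S_R,\dia\cup\{0\})$ or $(S_P,\dia)$.
\end{propo}
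\begin{proof}
Let $S,S_0,S'$ be the profiles and $Q$ the polygon of $Y$. The forms $\varphi$ are $a$, $b$ and $a\pm b$.

Suppose first that the type is $(\bullet\bullet\bullet)$. Choose $\ell,\ell'$ such that $Y_0$ has the roots $\ell+\ell'+S_0$. By Lemma \ref{three}, $\varphi(S)$ is a progression with at most three terms and the same difference as $\varphi(S_0)$. Hence $S$ lies in one colour class of a $3\times3$ chessboard. This holds in the coordinates $a,b$ if $0\notin S_0$, and in the coordinates $a\pm b$ if $0\in S_0$. As $Q$ has at least four vertices, it is a square, a contradiction.

So the type is $(\bullet\bullet\bullet\,\circ)$. Write the unmarked root as $\ell-\ell'$. Since $|a(S_0)|=3$, Lemma \ref{four}(2) gives $\ell+\ell'\in Y_0$. Rescale $\ell,\ell'$ by the same factor and shift them by the same element of $X$, such that $Y_0$ has the roots $\ell+\ell'+S_0$.

By Lemma \ref{four}(3), $\varphi(S)=\varphi(S')$ is a progression with two, three or four terms. If $c$ is its midpoint and $\delta$ its difference, then $\varphi(S_0)\subseteq 2c+\{0,\pm\delta\}$. Whenever $\varphi(S_0)=\{0,\pm1\}$, it follows that
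\begin{equation}\label{values}
\varphi(S)\ \text{ is one of }\ \{\pm\tfrac12\},\quad\{0,\pm1\},\quad\{\pm\tfrac12,\pm\tfrac32\}.
\end{equation}
This always applies to $\varphi=a$ and $\varphi=b$.

\emph{Case $0\in S_0$.} Then \eqref{values} holds for all four forms, so $Q=-Q$. If $a$ and $b$ are both integral or both half-integral on $S$, then $|a|+|b|\le1$ and $Q$ is a square. We may therefore assume that $b(S)=\{0,\pm1\}$ and that $a$ is half-integral. Then
\[ S\subseteq\{(\pm\tfrac12,\pm1),\,(\pm\tfrac12,0),\,(\pm\tfrac32,0)\}. \]
Suppose that $(\pm\frac32,0)\in S$. By Lemma \ref{polygon}(1), $Q$ is the full hexagon, and by (H) the set $S$ consists of its six vertices. Then $\Ac_Y$ has $t_4=1$, $t_3=9$ and $t_2=12$, contrary to \eqref{melchior}. So $Q=[-\frac12,\frac12]\times[-1,1]$, and Lemma \ref{polygon}(3) gives $S=S_R$.

\emph{Case $0\notin S_0$.} For $\varphi=a\pm b$ we have $\varphi(S_0)=\{\pm1\}$. By Lemma \ref{four}(3), either $\varphi(S)=\{\pm\frac12\}$, or $\delta=2$ and $c=\pm\frac12$. In both cases $\varphi$ is half-integral on $S$. So we may again assume that $b(S)=\{0,\pm1\}$ and that $a$ is half-integral.

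If $(a+b)(S)=\{\pm\frac12\}$, then $Q$ is a rectangle with a side $\frac12d_1$, although $b$ is integral. Hence $a+b$ is constant modulo $2$ on $S$. After changing the sign of $e_1$ if necessary, this means that $S\subseteq S_P$. The only rectangles with vertices in $S_P$ are squares, so $Q$ has five vertices. These are the points of $S_P$ other than $(\frac12,0)$. Finally $(\frac12,0)\in S$ by \eqref{values}.

In both cases $S'$ has the same polygon and the same values as $S$, and the same argument gives $S'=S$.
\end{proof}

\section{The flats of rank two and three}\label{s4}

\subsection{Rank two}

Let $\Ac$ be irreducible of rank five, and let $X$ be a flat of rank two with at least four roots. Then $\Bc=\Ac^X$ is irreducible of rank three. Its lines are the flats of rank three containing $X$, and its vertices are the flats of rank four containing $X$. A \emph{junction} is a vertex on at least two marked lines. It is \emph{ordinary} if it lies on exactly two.

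\begin{lemma}\label{junction}
A vertex on a marked line is either a double point whose other line is unmarked, or a junction. Junctions are irreducible flats, so no two consecutive lines at a junction are unmarked. The marked lines do not all pass through one point.
\end{lemma}
\begin{proof}
Let $Z$ be a vertex on a marked line $Y$. If $Z$ is reducible, it has just one root outside $Y$, and we are in the first case. If $Z$ is irreducible, it lies on at least three lines and no two consecutive ones are unmarked. So it is a junction.

Marked lines exist by Lemma \ref{basic}(1). If all of them passed through one point, then all other vertices of a marked line would be double points. This contradicts Lemma \ref{basic}(2).
\end{proof}

\begin{theor}\label{H}
Every irreducible simplicial arrangement of rank at least five satisfies \textup{(H)}.
\end{theor}
\begin{proof}
By Lemma \ref{basic}(1) we may assume that the rank is five. Let $X$ be as above. The Sylvester--Gallai theorem states that finitely many lines in the real projective plane which are not all concurrent have a point on exactly two of them. So there is an ordinary junction, and $X$ is a $B_2$-flat by Proposition \ref{ordinary}.
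\end{proof}

\subsection{Rank three}

We keep the above notation. Let $Y$ be a marked line whose polygon is not a square. By Proposition \ref{ordinary}, no junction on $Y$ is ordinary. Send $Y$ to infinity. Then every finite marked line has a parallel marked line, and at least two directions occur. So the convex hull $P$ of the finite junctions is two-dimensional.

Let $N$ be a vertex of $P$. Let $\psi$ be a generic affine function which vanishes at $N$ and is negative on $P\setminus\{N\}$. Suppose that three marked lines pass through $N$, and consider their rays in the half-plane $\psi>0$. A marked line parallel to the middle ray meets one of the outer rays. This gives a junction outside $P$, which is impossible. Hence $N$ is ordinary.

By Proposition \ref{ordinary} we can choose affine coordinates $u,v$ with the following properties. The marked lines through $N$ are $u=0$ and $v=0$, the unmarked ones are $u=\pm v$, and $\psi=c_1u+c_2v$ with $c_2>c_1>0$.

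\begin{propo}\label{hull}
After multiplying $u$ and $v$ by a common positive factor, put
\[ f_1=-u,\qquad f_2=-v,\qquad f_3=1+u+v. \]
Let $Z_i$ be the point at infinity of the line $f_i=0$.
\begin{enumerate}
\item The finite lines through $Z_1$ are $f_1=0,\frac12,1$. The flat $Z_1$ is as in Proposition \ref{exc}, with $Y_0$ the line $f_1=0$. In particular $Y$ has profile $S_R$ or $S_P$.
\item The line $f_1=f_2$ meets $Y$ in a double point adjacent to $Z_1$ and $Z_2$. No marked line passes through the point $f_1=f_2=1$.
\item For $i=1,2,3$, the outermost lines through $Z_i$ are $f_i=0$ and $f_i=1$. The first is marked and has the same square polygon as $f_1=0$. The second is unmarked, and the finite line next to it has the same polygon as $Y$.
\end{enumerate}
\end{propo}
\begin{proof}
\emph{The positive quadrant.} No marked line meets a positive half-axis, apart from the axes themselves, because $\psi>0$ there. So no marked line has positive slope, and no line $u=c>0$ is marked. There is no unmarked line $u=c>0$ either. Indeed, there could be only one, and Lemma \ref{same} would show that the polygon of $Y$ is a square. Likewise there is no line $v=c>0$.

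The vertices of $Y$ in directions of positive slope are consecutive double points. So there is only one, say $o$, and it lies on $u=v$. The triangle on the edge $Z_1o$ on the side of the quadrant has its other sides on $u=0$ and $u=v$. Hence the positive $v$-axis contains no vertex.

\emph{Steep lines.} Call a marked line other than $u=0$ \emph{steep} if it is vertical or has slope less than $-1$. A steep line meets $u+v=0$ at a point with $u<0$. On its upward ray from this point we have $\psi>0$, since $c_2>c_1$. All finite vertices on this ray are therefore double points. By Lemma \ref{basic}(2), the initial point is the only one.

Consider two parallel lines, each of which is steep or equal to $u=0$, and the half-strip between them above $u+v=0$. Its two unbounded sides carry no vertices except their initial points. So no line of another direction enters it, and all vertices on its base other than $N$ are double points. There is thus at most one such vertex. We conclude:
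\begin{itemize}
\item No two steep lines are parallel. Hence $Y$ has no junction in a direction of slope less than $-1$.
\item There is exactly one vertical steep line, and it is next to $u=0$.
\end{itemize}
Proposition \ref{exc} now applies to $Z_1$. Its four lines are $\ell$, $\ell+\ell'$, $\ell'$, $\ell-\ell'$, with $\ell$ at infinity. After rescaling, the vertical lines are thus $u=0,-\frac12,-1$. This proves (1).

\emph{A second thin class.} The double point $z=(-\frac12,\frac12)$ is adjacent to $N$ and $Z_1$. The second triangle on the edge $zN$ has a side on $v=0$. The second triangle on the edge $zZ_1$ has a side on $u=-1$. So the other two neighbours of $z$ are $(-\frac12,0)$ and $(-1,1)$, and they are joined by an edge. Hence $2u+v=-1$ is a line of $\Bc$. By the first item above, its point at infinity $o'$ is a double point and is the only vertex of $Y$ between $Z_1$ and $Z_3$.

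\emph{The outermost lines.} Apply Lemma \ref{mirror} to the thin classes $o$ and $o'$ of $\Bc$. The lines $u=0$ and $u=-1$ meet $u=v$ in $(0,0)$ and $(-1,-1)$. They meet $2u+v=-1$ in $(0,-1)$ and $(-1,1)$. This gives the outermost lines stated in (3).

At $(-1,-1)$ two consecutive lines are unmarked, so all lines there are unmarked by Lemma \ref{junction}. This completes (2) and shows that $f_2=1$ is unmarked. The line $f_3=1$ is $u+v=0$, which is unmarked as well. The remaining claims follow from Lemma \ref{same}, applied at $(0,0)$, at $(0,-1)$ and at the points $Z_i$.
\end{proof}

\begin{theor}\label{rank3}
Let $\Ac$ be irreducible of rank at least five, and let $Y$ be an irreducible flat of rank three. Then $\Ac_Y$ is exceptional or isomorphic to $\Ac_3^k$ for some $0\le k\le3$.
\end{theor}
\begin{proof}
We may assume that $r=5$. Suppose first that $Y$ contains no $B_2$-flat; this case also occurs in \cite{Ge}. By \eqref{melchior} there is a flat $X\subset Y$ with two roots. The polygon of $Y$ along $X$ is a parallelogram, and its sides contain no further points of the profile. By Lemma \ref{polygon}(2), applied at the four corners, only the centre can be added. This gives $\Ac_3^0$ or $\Ac_3^1$.

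If the polygon of $Y$ along some $B_2$-flat is not a square, then $Y$ is exceptional by Proposition \ref{hull}. Otherwise all these polygons are squares. By (H) and Lemma \ref{polygon}(3), the profile contains the midpoints of all sides of such a square or of none. If it contains none for some $B_2$-flat, then Lemma \ref{polygon}(3) shows that it is $\dia$ or $\dia\cup\{0\}$. This gives $\Ac_3^2$ or $\Ac_3^3$.

In the remaining case the neighbours of every quadruple point of $\Ac_Y$ are alternately double and quadruple. So every triangle at a quadruple point has multiplicities $(2,4,4)$. Each side of such a triangle contains a quadruple point, so all triangles are of this kind. Counting corners gives $t_2=t_4$, contrary to \eqref{melchior}.
\end{proof}

\section{Integrality}\label{s5}

In this section $\Ac$ is irreducible of rank $r\ge3$, and every irreducible flat of rank three is exceptional or of type $\Ac_3^k$. In particular (H) holds. All these flats are crystallographic, and we fix \emph{standard roots} for them. In the exceptional cases we take the roots listed in \cite{CH}. For $\Ac_3^k$ we take $\pm\ep_i\pm\ep_j$ and $\pm2\ep_1,\dots,\pm2\ep_k$. For $\Ac_3^3$ we also admit the root system $B_3$. For a basis of standard roots, all numbers $a_{ij}$ lie in $\{0,1,2\}$.

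\subsection{Reduction modulo three}

We first describe how the numbers $a_{jk}$ change on passing from a basis of $K$ to the induced basis of $K_i$.
\begin{itemize}
\item[(P1)] They do not change if $i\in\{j,k\}$ or if $\sn{\al_i,\al_j,\al_k}$ is reducible.
\item[(P2)] Otherwise $\al_i,\al_j,\al_k$ are positive multiples of a standard basis of this flat. The corresponding induced roots are the same multiples of the adjacent standard basis.
\end{itemize}

By Lemma \ref{tree} some chamber has a basis with all $a_{ij}\in\{0,1,2\}$. We claim that in all bases obtained from it by successive wall crossings, the nonzero $a_{ij}$ are powers of two. Indeed, if this holds for $K$, then the ratios of the multiples in (P2) are powers of two, because the graph on $i,j,k$ is connected. So it holds for $K_i$.

All these bases therefore span the same $\ZZ[\frac12]$-module $\Lambda$. Every hyperplane has a \emph{primitive} root in $\Lambda$, unique up to units. For every flat $X$, the module $\Lambda\cap X$ is a direct summand of $\Lambda$. We write $\bar X$ for its image in the $\FF_3$-vector space $\Lambda/3\Lambda$. If $Y$ is irreducible of rank three, then, up to a common scalar, its standard roots are primitive and span $\Lambda\cap Y$.

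\begin{lemma}\label{mod3}
\begin{enumerate}
\item Primitive roots of distinct hyperplanes are linearly independent modulo $3$.
\item Three independent primitive roots which span a non-exceptional flat are independent modulo $3$.
\item Let $X$ be a $B_2$-flat. Every nonzero element of $\bar X$ is the image of a primitive root in $X$. A subspace of dimension three containing $\bar X$ contains the images of at most nine roots outside $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $A_1\times A_1$, $A_2$ and $B_2$, the determinant of two independent roots is a power of two up to sign. The same holds for three independent roots of $B_3$. This proves (1) and (2). Part (3) follows from (1), since a projective line over $\FF_3$ has $4$ points and a projective plane has $13$.
\end{proof}

\subsection{Arrangements with an exceptional flat}

\begin{theor}\label{exceptional}
Suppose that $r\ge5$ and that $\Ac$ has an exceptional flat. Then $r=5$, and $\Ac$ is isomorphic to Nr.~5 or Nr.~6 of rank five in \cite[App.~B]{CH}.
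\end{theor}
\begin{proof}
Let $Y$ be exceptional, with profile $S_R$ or $S_P$ along $X$. The form $a+b$ takes four values on $S_R$, and the form $a$ takes four values on $S_P$. So the restriction of $\Ac$ to some hyperplane has a flat of rank two with five roots. By Theorem \ref{H} we get $r=5$.

We use the notation of Proposition \ref{hull}. The pair $\{e_1,e_2\}$ in Proposition \ref{exc} is determined by $Y$: it is the pair containing the direction of two parallel edges of its polygon. Let $\mathcal Z$ be the set of vertices on $Y$ which lie on both of the following:
\begin{itemize}
\item another line with the same polygon as $Y$, and hence with six roots outside $X$;
\item a line whose polygon is a square with diagonals parallel to $e_1,e_2$.
\end{itemize}

We claim that $|\mathcal Z|\le4$. Otherwise $\bar Z=\bar Z'$ for two distinct $Z,Z'\in\mathcal Z$, since only four subspaces of dimension four contain $\bar Y$. There are four subspaces of dimension three between $\bar X$ and $\bar Z$. By Lemma \ref{mod3}(3), a line with six roots cannot share such a subspace with another marked line. There are three such lines, including $Y$. So the two lines with square polygons share the fourth subspace.

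The vertices of the two squares then reduce to two translates of $\dia$ in an affine plane over $\FF_3$. These translates meet, because $\dia-\dia=\FF_3^2$. This contradicts Lemma \ref{mod3}(1) and proves the claim.

Every vertex of $P$ yields a triple $\{Z_1,Z_2,Z_3\}\subseteq\mathcal Z$, and any two of these triples have two elements in common. By Proposition \ref{hull}(3), the function $f_i$ is determined by $Z_i$. Since $f_1+f_2+f_3=1$, all triples coincide. Every vertex of $P$ is thus a common zero of two of the $f_i$. So $P$ is the triangle $f_1,f_2,f_3\ge0$.

At each vertex of this triangle we may now choose $\psi$ such that either of the two marked lines becomes $u=0$. Parts (1) and (2) of Proposition \ref{hull} therefore hold for all permutations of the indices. This accounts for all vertices of $Y$. Homogenize the $f_i$ and put $t=f_1+f_2+f_3$. Then $\Bc$ consists of
\[ \text{the marked lines } t,\ f_i,\ 2f_i-t\quad\text{and the unmarked lines } t-f_i,\ f_i-f_j. \]

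The vertex $f_i=f_j=t$ lies on no marked line, so as a flat it is a product of $X$ and a flat of rank two. It follows that the six unmarked roots span a complement of $X$ in $V^*$. We identify this complement with $V^*/X$.

Apply Proposition \ref{ordinary} at the vertices of $P$. After scaling $e_1,e_2$, the polygon of the line $f_i$ with respect to $2f_i$ has vertex set $\dia$ for each $i$. Now apply Proposition \ref{exc} at $Z_i$, with $\ell=t$ and $\ell'=2f_i-t$. The roots of $\Ac$ outside $X$ are
\[ t+S,\qquad 2f_i-t+S,\qquad 2f_i+S_0,\qquad t-f_i,\qquad f_i-f_j , \]
where $(S,S_0)$ is one of the two pairs in that proposition. So there are at most two possibilities for $\Ac$, with $46$ and $49$ hyperplanes.

The crystallographic arrangements Nr.~5 and Nr.~6 of rank five have $46$ and $49$ hyperplanes. In both of them the first three simple roots span an exceptional flat. They are therefore the two possibilities.
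\end{proof}

\subsection{Arrangements without exceptional flats}

Assume now that $\Ac$ has no exceptional flat. Then every marked flat over a $B_2$-flat has profile $\dia$ or $\dia\cup\{0\}$, for one of the two choices of diagonals.

\begin{lemma}\label{fourclasses}
Let $X$ be a $B_2$-flat and $Z\supset X$ a flat of rank four. The flats of rank three between $X$ and $Z$ have distinct images modulo $3$. In particular there are at most four of them.
\end{lemma}
\begin{proof}
Suppose that $Y\ne Y'$ and $\bar Y=\bar Y'$. Take primitive roots $\beta\in Y\setminus X$ and $\beta'\in Y'\setminus X$. By Lemma \ref{mod3}(1),(3) we have $\beta'\equiv\pm\beta+\gamma$ for a primitive root $\gamma\in X$. This contradicts Lemma \ref{mod3}(2).
\end{proof}

A $B_2$-flat $X$ is \emph{rigid} if it lies in a flat $Y$ of type $\Ac_3^2$. The pair parallel to the diagonals of the polygon of $Y$ is called \emph{long}, and the other pair \emph{short}. This agrees with the lengths of the standard roots of $Y$. We have to show that these labels are consistent.

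\begin{lemma}\label{complete}
Let $\gamma,y,z$ be linearly independent, and let $\gamma$, $y\pm\gamma$ and $z\pm\gamma$ be roots. Put $F=\sn{\gamma,y,z}$.
\begin{enumerate}
\item If $|\sn{y,\gamma}|=|\sn{z,\gamma}|=3$, then $y+z$ or $y-z$ is a root.
\item Let $z$ be a root. Then $y+z$ and $y-z$ are both roots, or one of the four vectors $y\pm2z\pm\gamma$ is a root.
\item Let $z$ be a root and $|\sn{y,\gamma}|=3$. Then one of the following holds.
\begin{enumerate}
\item Both $y\pm z$ are roots, and $F$ is of type $\Ac_3^2$ with $\gamma$ long.
\item For some sign $\epsilon$, both $y+2\epsilon z\pm\gamma$ are roots. Moreover $F$ is of type $\Ac_3^2$ with $\gamma$ short, unless $y+\epsilon z$ is a root.
\end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) we work in $\Ac_3^k$. If $\gamma=\ep_1$, then $y$ and $z$ are $\ep_2$ and $\ep_3$ up to sign and order. If $\gamma=\ep_1-\ep_2$, then up to sign and symmetry they are two of the vectors $\ep_1+\ep_2\pm2\ep_3$ and $3\ep_1+\ep_2$. The claim holds in each case.

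If $z$ is a root, consider the profile of $F$ along the $B_2$-flat $\sn{z,\gamma}$. The segment from $y-\gamma$ to $y+\gamma$ is a diagonal, a side, or half a diagonal of its square. This gives (2). The last possibility is excluded if $|\sn{y,\gamma}|=3$, which gives (3).
\end{proof}

\begin{propo}\label{consistent}
Let $X\subset Y$ be a $B_2$-flat in a flat of type $\Ac_3^2$, and let $Y'\ne Y$ be another marked flat over $X$.
\begin{enumerate}
\item If $Y'$ is of type $\Ac_3^2$, then $Y$ and $Y'$ define the same long pair of $X$.
\item If $Y'$ is of type $\Ac_3^3$, then all three $B_2$-flats in $Y'$ are rigid. Their long pairs are the long roots for one of the root systems $B_3$, $C_3$ of $Y'$.
\end{enumerate}
\end{propo}
\begin{proof}
The roots of $Y\setminus X$ are $x\pm e_1$ and $x\pm e_2$, and $x$ is not a root. Let $x'\in Y'$ be the centre of the square of $Y'$. We say that the \emph{class} $sx+s'x'$ occurs if $\sn{X,sx+s'x'}$ is a flat. By Lemma \ref{fourclasses} at most four classes occur, and $x,x'$ are two of them. The sides of the square of $Y$ have the endpoints $2x\pm d_2\pm d_1$, up to the factor $2$. In this proof, (C1)--(C3) refer to the three parts of Lemma \ref{complete}.

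(1) Suppose not. Then the roots of $Y'\setminus X$ are $x'\pm d_1$ and $x'\pm d_2$, and $x'$ is not a root. Apply (C1) with
\[ (\gamma,y,z)=(e_1,\,x,\,x'\pm e_2),\ (e_2,\,x,\,x'\pm e_1),\ (d_1,\,2x\pm d_2,\,x'),\ (d_2,\,2x\pm d_1,\,x'). \]
One of the classes $x\pm x'$ and one of the classes $2x\pm x'$ occurs, and there is no room for more. After replacing $x'$ by $-x'$ if necessary, we get the roots $x+x'\pm e_i$ and $2x+\epsilon x'\pm d_i$ for a fixed sign $\epsilon$.

Consider $(\gamma,y,z)=(e_1,x,x+x')$. If $z$ were a root, (C2) would give the root $x'$ or a fifth class. So (C1) applies and shows that $2x+x'$ is a root; in particular $\epsilon=1$. Now (C2) with $(d_1,x',2x+x')$ gives the root $x$ or a fifth class, a contradiction.

(2) Here $x'$ is a root, and there are two cases.

\emph{Case 1: the other roots of $Y'\setminus X$ are $x'\pm e_i$.} By symmetry it suffices to show that $\sn{x',e_1}$ is rigid with $e_1$ long. Apply (C3) with $(e_1,x,x')$. In case (a) we are done. So assume case (b), say with the roots $x+2x'\pm e_1$.

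We may take $e_1$ to be primitive, and then $x+e_1$ and $x'+e_1$ are primitive. The classes $x+2x'$ and $x-x'$ agree modulo $3$, so the latter does not occur. Apply (C1) with $(d_2,\,2x+d_1,\,2x'\pm d_1)$ and with $(d_2,\,2x-d_1,\,2x'-d_1)$. It follows that $x+x'$ and $x+x'\pm d_1$ are roots. So $\sn{x+x',d_1}$ is a $B_2$-flat.

Put $\beta=x'+e_1$. Then $\beta$ and $\beta\pm(x+x')$ are roots, so $\beta$ is the centre of a square profile along this flat. As $\beta-d_1=x'-e_2$ is a root, so is $\beta+d_1$. But $\beta+d_1$ lies in $Y'$ and is not one of its roots, a contradiction.

\emph{Case 2: the other roots of $Y'\setminus X$ are $x'\pm d_i$.} It suffices to show that $\sn{x',d_1}$ is rigid with $d_1$ short. By (C1) with $(e_1,x,x'+e_2)$, one of the classes $x\pm x'$ occurs. Apply (C3) with $(d_1,\,2x\pm d_2,\,x')$. Case (a) would give both classes $2x\pm x'$, hence five classes. So (b) holds for both signs of $d_2$, with the same $\epsilon$.

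We are done unless both $2x+\epsilon x'\pm d_2$ are roots. In that case the four classes are $x$, $x'$, $x+\epsilon x'$ and $2x+\epsilon x'$. Then (C2) with $(d_2,\,2x+\epsilon x',\,x')$ gives the root $x$ or a fifth class, a contradiction.
\end{proof}

\begin{theor}\label{classical}
Let $\Ac$ be an irreducible simplicial arrangement of rank at least three. If all its irreducible flats of rank three are of type $\Ac_3^k$, then $\Ac$ is crystallographic.
\end{theor}
\begin{proof}
By Proposition \ref{consistent}(1), every rigid flat has a well-defined long pair. Call a basis of a chamber \emph{good} if all $a_{ij}$ are integers, and $a_{ij}=2$ whenever $\sn{\al_i,\al_j}$ is rigid with $\al_j$ long. The chamber of Lemma \ref{tree} has a good basis. We show that a good basis of $K$ induces a good basis of $K_i$.

By (P1) we need only consider indices $j,k$ such that $Y=\sn{\al_i,\al_j,\al_k}$ is irreducible of rank three. The numbers $a_{\bullet\bullet}$ of the three roots agree with those of a standard basis of $Y$. This is automatic for $\Ac_3^0$ and $\Ac_3^1$, and it holds by goodness for $\Ac_3^2$. For $\Ac_3^3$ it holds for one of the choices $B_3$, $C_3$. By goodness and Proposition \ref{consistent}(2), the long pair of every rigid flat in $Y$ consists of long standard roots.

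Since the graph on $i,j,k$ is connected, $\al_i,\al_j,\al_k$ are a common multiple of the standard basis. By (P2) the same is true for the induced roots. So the conditions on $j,k$ hold at $K_i$.

All bases obtained by successive wall crossings are thus good, and they span the same lattice. Choose primitive vectors of this lattice as normal vectors. Then the normals of the walls of any chamber form a basis of the lattice, so $\Ac$ is crystallographic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{rank3}, the hypothesis of this section holds. If there is an exceptional flat, then $\Ac$ is crystallographic by Theorem \ref{exceptional}. Otherwise it is crystallographic by Theorem \ref{classical}.

By \cite[Thm.~1.1]{Cu11} and \cite[Thm.~1.1]{CH}, an irreducible crystallographic arrangement of rank $r\ge5$ is of type $A_r$, $B_r$, $C_r$ or $D_r$, belongs to a series of $r-1$ further arrangements, or is sporadic. The types $B_r$ and $C_r$ define the same arrangement, and the series consists of $\Ac_r^1,\dots,\Ac_r^{r-1}$. There are $6+4+2+1$ sporadic arrangements in the ranks $5$ to $8$ and none in higher rank.
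\end{proof}

\begin{remar}
Theorem \ref{classical} also applies in rank four. Together with the first step in the proof of Theorem \ref{rank3}, it shows that every irreducible simply laced simplicial arrangement is crystallographic. This removes the hypothesis on the characteristic polynomial from the finiteness theorem in \cite{Ge}.
\end{remar}

\appendix
\section{Summary}

The table gives the number of irreducible simplicial arrangements up to linear isomorphism. The sporadic ones are told apart from the others by their numbers of chambers, see \cite[Table 1]{CH}.

\begin{center}
\begin{tabular}{|c|c|l|}
\hline
Rank & Number & Numbers of hyperplanes of the sporadic arrangements\\
\hline
$5$ & $13$ & $25,\ 30,\ 33,\ 41,\ 46,\ 49$\\
$6$ & $12$ & $36,\ 46,\ 63,\ 68$\\
$7$ & $11$ & $63,\ 91$\\
$8$ & $11$ & $120$\\
$r>8$ & $r+2$ & none\\
\hline
\end{tabular}
\end{center}

\end{document}
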